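# An invariance principle towards SLE$_6$ for peeling explorations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Brownian half-plane can be explored by repeatedly removing a filled metric ball of radius $\varepsilon$ centred on the current boundary. We prove that, as $\varepsilon\to0$, the successive centres trace a chordal SLE$_6$ independent of the surface. This holds for every rule of choice of the centres that has no macroscopic drift along the boundary, including deterministic rules. The same statement is proved for the peeling algorithms of the uniform infinite half-plane quadrangulation. Both results rest on a rigidity theorem, which characterises SLE$_6$ by a spatial Markov property without any topological assumption on the explored set.

## 1 Introduction

This work is concerned with the curves obtained by iterating the spatial Markov property of Brownian geometry. We show that, in the absence of drift, they all have the same scaling limit, the Schramm–Loewner evolution SLE$_6$. Let us first recall the discrete picture.

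A random planar map with a boundary can be *peeled* [3]. One selects a boundary edge, reveals the face behind it, removes the regions that this face separates from infinity, and starts again. The law of the unexplored map does not depend on the algorithm that selects the edges, but the path of selected edges does. For one algorithm, which follows an interface of critical face percolation, Gwynne and Miller [16] proved that this path converges to SLE$_6$ on a Brownian surface.

Brownian surfaces are built from Brownian motion indexed by the Brownian tree, and their spatial Markov properties reflect the excursion theory of this process [1, 19]. Riera and Rosales-Ortiz [27] have extended that theory to Markov processes indexed by Lévy trees. Among their motivations, they mention a finer understanding of metric explorations, and the recovery of a surface from the disks that an exploration cuts out. These are the questions studied here.

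The Brownian half-plane $\mathcal W$ carries a metric, an area measure and a length measure on its boundary. Remove from it the ball of radius $\varepsilon$ around a boundary point $x_0$, together with the bounded components of the complement of this ball. Le Gall and Riera [22] proved that what remains is a new Brownian half-plane, independent of the removed piece. A segment of the old boundary has been replaced by a newly *exposed arc*. We may then choose a point $x_1$ on the new boundary, and iterate.

Let $S_i$ be the signed boundary length from the midpoint of the $i$-th exposed arc to $x_i$. A *peeling rule* chooses $S_i$ as an arbitrary function of the first $i$ removed pieces and of independent randomness. The rule may depend on $\varepsilon$. Our main result is the following [Theorem 5.1].

> **Theorem.** Suppose that $\max_{i\le t\varepsilon^{-3}}|S_1+\dots+S_i|\to0$ in probability, for every $t>0$. Then, jointly with $\mathcal W$, the path $(x_{\lfloor t\varepsilon^{-3}\rfloor})_{t\ge0}$ converges in distribution, uniformly on compact sets, to a chordal SLE$_6$ independent of $\mathcal W$ and parametrised by quantum natural time.

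Here SLE$_6$ refers to the conformal structure of Miller and Sheffield [25], which plays no part in the definition of the exploration.

One admissible rule moves to the left or right end of the exposed arc according to a fair coin. This is the continuum version of the exploration of a percolation interface. Another is the *midpoint rule* $S_i=0$. The path is then a deterministic function of the surface, and all the randomness of the limiting curve comes from the small scales of the metric. This gives a metric construction of SLE$_6$ on a given sample of the surface [Corollary 5.3]. Some assumption on the rule is needed, as the example of peeling by layers shows.

The same proof applies to random maps.

> **Theorem.** Consider any peeling algorithm of the uniform infinite half-plane quadrangulation with simple boundary. Suppose that its displacements satisfy $\max_{i\le m}|S_1+\dots+S_i|=o(m^{2/3})$ in probability. Then the rescaled map, decorated by the path of peeled edges, converges to the Brownian half-plane decorated by an independent SLE$_6$.

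It is classical that the boundary lengths of such explorations converge to the stable processes that encode SLE$_6$; see [4, 9]. The difficulty is to pass from these lengths to the path. Our tool is a rigidity theorem [Theorem 3.2]. Informally, if a decreasing family of Brownian half-planes has the Markov property and the boundary lengths of SLE$_6$, and loses a Brownian disk at each jump, then it is the family of unexplored regions of an SLE$_6$. Nothing is assumed about the set lying between the disks.

*Connection with the work of Gwynne and Miller* [16]. That work also characterises SLE$_6$ by a Markov property. It assumes in addition that the exploration is a continuous curve whose topology, including all self-intersections, is that of SLE$_6$. Checking this for percolation requires tightness and crossing estimates specific to the model.

We borrow from [16] the idea of replacing the unknown exploration by SLE$_6$ one short segment at a time. That idea has its roots in the resampling argument of [10]. Our observation is that, for chordal explorations, the cost of a replacement can be bounded in terms of the SLE$_6$ segment alone. The cost is the squared Euclidean diameter of this segment, and the total cost vanishes because SLE$_6$ has dimension smaller than $2$. No estimate on the unknown exploration is therefore needed, not even tightness. A different uniqueness theorem for the welding of SLE$_\kappa$, in which a homeomorphism is given from the start, appears in [23].

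*Related works and scope.* Scaling limits of iterated peelings of the Brownian half-plane are also the subject of the recent preprint [26], whose results are not used here. We claim no novelty for the convergence of the boundary lengths. We do not prove that the drift condition is necessary. We also do not treat models such as Voronoi percolation, whose boundary conditions keep a memory of the past.

*The paper is organised as follows.* Section 2 states the known results that we use. Section 3 proves the rigidity theorem. In Section 4 we describe the two peeling models and their large holes. Section 5 proves the invariance principle.

## 2 Preliminaries

We write $\mathbb H$ for the upper half-plane. A *chart* is an injective open map, from an open subset of a measured metric space into another such space, which preserves the measure and is an isometry near every point. Constants $C$ may change from line to line.

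### 2.1 Brownian surfaces as labelled forests

Let $\mathbb N_y$ be the excursion measure of the Brownian snake started from $y$. Let $I$ be an interval and $Y:I\to\mathbb R_+$ a continuous function. Graft on one side of $I$ the labelled trees of a Poisson measure with intensity
$$2\,\mathrm du\;\mathbb N_{Y_u}\big(\,\cdot\cap\{\text{all labels are positive}\}\big).$$
Write $\Lambda$ for the labels, with $\Lambda=Y$ on $I$. The contour of the forest is regarded as cyclic. For two points $a,b$, set
$$d^\circ(a,b)=\Lambda_a+\Lambda_b-2\max_J\inf_J\Lambda ,$$
where $J$ ranges over the contour intervals with endpoints $a$ and $b$. Let $d(a,b)$ be the infimum of $\sum d^\circ(a_{j-1},a_j)$ over finite chains from $a$ to $b$. The quotient by $\{d=0\}$ carries an area measure $\mu$, given by contour time, and a boundary curve $\xi$, the image of $I$. The root is $o=\xi(0)$.

**(B1)** [8, 20, 21]. If $I=\mathbb R$ and $Y/\sqrt3$ is made of two independent five-dimensional Bessel processes started from $0$, one obtains the Brownian half-plane. Its law is invariant under shifts and under reversal of $\xi$. If $I=[0,\ell]$ and $Y/\sqrt3$ is a five-dimensional Bessel bridge from $0$ to $0$, one obtains the free Brownian disk of perimeter $\ell$, rooted at a uniform boundary point. In both cases $\Lambda=d(o,\cdot)$. For disks we extend $\xi$ periodically.

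The *hull* of radius $\varepsilon$ in the half-plane is the complement of the unbounded component of $\{\Lambda>\varepsilon\}$. It meets the boundary along $\xi([-G,D])$, where $G$ and $D$ are the last passage times of $Y$ at $\varepsilon$ on the two sides. By [11], these are independent copies of $\varepsilon^2/(6\gamma_{3/2})$, where $\gamma_{3/2}$ is a Gamma variable of parameter $3/2$. In particular
$$\mathbb E[D]=\varepsilon^2/3,\qquad \varepsilon^{-3}\,\mathbb P(D>x)\xrightarrow[\varepsilon\to0]{}\Pi(x):=\frac{(6x)^{-3/2}}{\Gamma(5/2)}.\tag{2.1}$$

**(B2)** [22]. The closure of the complement of the hull, with its intrinsic metric, is a Brownian half-plane. Its boundary curve is obtained from $\xi$ by replacing $\xi([-G,D])$ with an arc of length $E$, and we root it at the midpoint of this arc. This half-plane is independent of the hull, seen as an intrinsic measured metric space with its boundary and the numbers $G,D,E$. The variable $E$ is exponential with mean $2\varepsilon^2/3$.

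### 2.2 The conformal structure

By [25], [19] and [14], the Brownian half-plane and the Brownian disks are isometric to the $\sqrt{8/3}$-quantum wedge of weight $2$ and to quantum disks. The isometries preserve area and boundary length, and the Brownian surface determines the quantum surface.

We always use the following embeddings. A half-plane is $\overline{\mathbb H}$, with $\xi$ increasing, $\xi(0)=0$ and $\xi(1)=1$. A disk of perimeter $\ell$ is $\overline{\mathbb H}\cup\{\infty\}$, with $\xi(0)=\infty$, $\xi(\ell/3)=0$ and $\xi(2\ell/3)=1$. The metric $d$ induces the usual topology. The measure $\mu$ determines the field [6], hence also $d$ and $\xi$.

We also need the following result of Gwynne, Miller and Sheffield [17, Section 3]. On any of these surfaces, consider the simple random walk on the Voronoi cells of a Poisson process of intensity $\lambda\mu$, started from the cell of $z$. As $\lambda\to\infty$, its quenched law converges in probability to the law of planar Brownian motion started from $z$. Paths are considered up to time change and until they leave a compact subset of $\mathbb H$, and the convergence is locally uniform in $z$.

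**Lemma 2.1.** *Consider two Brownian half-planes or disks, coupled in an arbitrary way. Almost surely, every chart from a connected open subset of the interior of the first one into the second one is holomorphic or antiholomorphic.*

*Proof.* Average over the Poisson points, and take a deterministic sequence $\lambda\to\infty$ along which the above convergence is almost sure on both surfaces.

Let $\phi$ be a chart. By invariance of domain, its image lies in $\mathbb H$. Let $B$ be a Euclidean disk such that $\phi$ is an isometry on a neighbourhood of $\overline B$. Couple the Poisson processes through $\phi$ on this neighbourhood. The cells become uniformly small, so with probability tending to $1$ the two walks correspond until they leave $B$ and $\phi(B)$.

Hence $\phi$ sends the harmonic measure of $B$ seen from $z$ to that of $\phi(B)$ seen from $\phi(z)$. It follows that $\phi$ and $\phi^2$ are harmonic, so $\partial\phi\cdot\bar\partial\phi=0$. Since $\partial\phi$ is holomorphic and $\bar\partial\phi$ is antiholomorphic, one of them vanishes identically. ∎

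### 2.3 SLE$_6$ on the Brownian half-plane

Let $\mathcal W$ be a Brownian half-plane, and let $\eta$ be an independent chordal SLE$_6$ from $0$ to $\infty$, parametrised by quantum natural time. We use the following notation.

- $K_t$ is the closed hull of $\eta[0,t]$.
- $\mathcal W_t$ is the surface $\mathbb H\setminus K_t$ rooted at $\eta(t)$, and $\xi_t$ is its boundary curve.
- $Z=(L,R)$ records the changes in the boundary lengths of $\mathcal W_t$ to the left and to the right of the root.
- $\mathcal D_u$ is the surface disconnected from infinity at time $u$, if there is one, rooted at $\eta(u)$.
- $\mathcal B_t=(Z|_{[0,t]},(\mathcal D_u)_{u\le t})$ is the *record* at time $t$.

For $s<t$, the *pieces* between times $s$ and $t$ are the elements of
$$\mathcal P(s,t)=\{\mathcal W_t\}\cup\{\mathcal D_u:\ s<u\le t\}.$$
Each piece $P$ comes with a conformal map $f_{s,P}:\mathbb H\to\mathbb H$, its inclusion into $\mathcal W_s$. We write $f_{s,t}$ when $P=\mathcal W_t$, and $f_{t,t}=\mathrm{id}$.

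The process $Z$ tells where the pieces touch the boundary of $\mathcal W_s$. For $v\ge s$, set
$$y_{s,v}=y+R_v-R_s\ \text{ if }y>0,\qquad y_{s,v}=y-L_v+L_s\ \text{ if }y<0.$$
Say that $y$ *survives* on a time interval $J$ if $\inf_{v\in J}\operatorname{sgn}(y)\,y_{s,v}>0$.

- If $y$ survives on $[s,t]$, we call $\xi_t(y_{s,t})$ an *$s$-contact point* of $\mathcal W_t$, with *address* $y$.
- If $y$ survives on $[s,u)$ and $\operatorname{sgn}(y)\,y_{s,u}<0$, we call $\xi_{\mathcal D_u}(y_{s,u-})$ an $s$-contact point of $\mathcal D_u$, with address $y$.

The $s$-contact points of $\mathcal W_t$ form two open half-lines. Those of $\mathcal D_u$ form an open arc, which is non-empty when $s$ is close to $u$.

The next statements come from [10, Theorems 1.15–1.18 and Corollary 1.19]; see also [15]. They hold for fixed $s<t$.

**(S1)** $L$ and $R$ are independent centred $3/2$-stable processes without positive jumps. We normalise time so that each has jumps of size larger than $x$ at rate $\Pi(x)$. The $\mathcal D_u$ are indexed by the jump times of $Z$. Given $Z$, they are independent free Brownian disks with perimeters $|\Delta Z_u|$.

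**(S2)** $\mathcal W_t$ is a Brownian half-plane independent of $\mathcal B_t$. The map $f_{0,t}$ is continuous on $\overline{\mathbb H}$, and $\eta(t+\cdot)=f_{0,t}\circ\eta_t$, where $\eta_t$ is an SLE$_6$ on $\mathcal W_t$.

**(S3)** The record $\mathcal B_t$ determines $K_t$ as a curve-decorated quantum surface. Explicitly, suppose that two copies $(\mathcal W,\eta)$ and $(\mathcal W',\eta')$ have the same record at time $t$. Then a.s. there is a homeomorphism $\phi:K_t\to K'_t$, holomorphic in the interior, such that $\phi\circ\eta=\eta'$ and $\phi\circ f_{0,\mathcal D_u}=f'_{0,\mathcal D_u}$ for $u\le t$. It respects boundary lengths:
$$\phi(\xi(y))=\xi'(y),\qquad \phi\big(f_{0,t}(\xi_t(y))\big)=f'_{0,t}(\xi'_t(y)),$$
whenever the argument of $\phi$ belongs to $K_t$.

**(S4)** For $P\in\mathcal P(s,t)$, the map $f_{s,P}$ sends the $s$-contact point with address $y$ to $\xi_s(y)$. The images of the pieces, with their $s$-contact points included, partition $\overline{\mathbb H}\setminus\eta_s[0,t-s]$. This is the geometric meaning of $Z$.

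## 3 A rigidity theorem

In this section we consider families of surfaces that fit together as in Section 2.3, but that are not assumed to come from a curve.

**Definition 3.1.** A *Markovian nest* consists of a process $Z$, disks $\mathcal D_u$ indexed by its jump times, half-planes $(\mathcal W_t)_{t\in\mathbb Q_+}$, and maps $f_{s,P}$, with the following properties for all rationals $0\le r<s<t$, and also for $s=0$.

- **(N1)** The pair $(Z,(\mathcal D_u))$ has the law described in (S1). Each $\mathcal W_t$ is a Brownian half-plane independent of $\mathcal B_t$.
- **(N2)** For $P\in\mathcal P(s,t)$, the map $f_{s,P}:\mathbb H\to\mathbb H$ is injective and holomorphic, and carries the area measure of $P$ to the restriction of that of $\mathcal W_s$. It extends continuously to the $s$-contact points, and sends the one with address $y$ to $\xi_s(y)$.
- **(N3)** The sets $f_{s,P}(\mathbb H)$, for $P\in\mathcal P(s,t)$, are disjoint, and $f_{r,P}=f_{r,s}\circ f_{s,P}$.

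**Theorem 3.2.** *For every Markovian nest there is a curve $\eta$ such that $(\mathcal W_0,\eta)$ is a Brownian half-plane decorated by an independent SLE$_6$, and the nest is the one associated with $\eta$ in Section 2.3.*

### 3.1 Two estimates

The first estimate is a variant of the area theorem.

**Lemma 3.3.** *Let $w\in\overline{\mathbb H}$ and $r>0$. Let $\Phi$ be injective and holomorphic outside $\overline B(w,r)\cup\overline B(\bar w,r)$. Suppose that $\Phi(\bar z)=\overline{\Phi(z)}$, and that $\Phi(z)=z+O(1/z)$ at infinity. Then, for a universal constant $C$,*
$$|\Phi(z)-z|\le C\,\frac{r^2}{|z-w|}\qquad\text{for all }z\in\overline{\mathbb H}\text{ with }|z-w|\ge10r .$$

*Proof.* Suppose that $\operatorname{Im}w\le2r$. Then $\Phi$ is univalent outside $\overline B(\operatorname{Re}w,3r)$. By the area theorem, the coefficient of $(z-\operatorname{Re}w)^{-j}$ in its expansion has modulus at most $(3r)^{j+1}$, and the claim follows.

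Suppose now that $\operatorname{Im}w>2r$. Cauchy's formula gives $\Phi(z)=z+u(z)+u^*(z)$, where $u(z)=\sum_{j\ge1}c_j(z-w)^{-j}$ and $u^*(z)=\overline{u(\bar z)}$. Set $\rho=3r/2$, $B=B(w,\rho)$ and $q=\|u'\|_{L^2(B^c)}$.

The curve $\Phi(\partial B)$ is a positively oriented Jordan curve. Computing the enclosed area with Laurent series gives
$$0\le\|1+(u^*)'\|_{L^2(B)}^2-q^2 .$$
The disk $B(w,5r/2)$ does not meet the mirror image of $B$. By subharmonicity, $\|(u^*)'\|_{L^2(B)}\le\frac35q$. Therefore $q\le\frac52\sqrt\pi\rho$. Since $q^2=\pi\sum_jj|c_j|^2\rho^{-2j}$, we get $|c_j|\le\frac52\rho^{j+1}$. We conclude using $|z-\bar w|\ge|z-w|$. ∎

For a path $\gamma$ with Euclidean diameter $r$ and final point $w$, set
$$e(\gamma)=\frac{r^2}{r+\operatorname{dist}(w,\{0,1\})},\qquad e_M(\gamma)=e(\gamma)\,\mathbf 1_{\{\gamma\subset B(0,M)\}} .$$

**Lemma 3.4.** *Let $\eta$ be as in Section 2.3. For all $M,T>0$, with $t_k=kT/n$,*
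$$\sum_{k=1}^n\mathbb E\big[e_M(\eta[t_{k-1},t_k])\big]\xrightarrow[n\to\infty]{}0 .$$

*Proof.* For $z\in\overline{\mathbb H}$, let $N_{z,r}$ be the number of crossings by $\eta$ of the annulus $B(z,2r/5)\setminus B(z,r/10)$.

We have $\mathbb E[N_{z,r}^2]\le C$, uniformly in $z$ and $r$. Indeed, $\eta$ is the limit of the interface of critical site percolation [29, 7]. If that interface crosses an annulus $m$ times, then at least $m/2-2$ disjoint black paths cross it without using the boundary condition. By the Russo–Seymour–Welsh and van den Berg–Kesten inequalities, this has probability at most $Ce^{-cm}$, as in [2].

We also have $\mathbb P(N_{z,r}>0)\le C\,(r/(r+\operatorname{Im}z))^{1/4}$, by [5, Proposition 4]. Set
$$V_r=\sum_z N_{z,r}\,\frac{r^2}{r+\operatorname{dist}(z,\{0,1\})},$$
where $z$ ranges over $\frac r{10}\mathbb Z^2\cap\overline{\mathbb H}\cap B(0,2M)$. For $r\le2M$, the Cauchy–Schwarz inequality gives
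$$\mathbb E[V_r]\le Cr^{1/8}\int_{\mathbb H\cap B(0,3M)}\frac{\mathrm d^2z}{(\operatorname{Im}z)^{1/8}\operatorname{dist}(z,\{0,1\})}\le C_M\,r^{1/8}.$$

A segment of $\eta$ with diameter in $(r,2r]$ crosses the annulus centred at the grid point nearest to its final point. Hence $\sum_ke_M(\eta[t_{k-1},t_k])\le C\sum_rV_r$, where the sum is over dyadic $r\le2M$ smaller than the largest diameter of the segments. This diameter tends to $0$ a.s., and dominated convergence applies. ∎

### 3.2 Replacing one segment

Fix a Markovian nest, a rational $T>0$ and an integer $n\ge1$, and set $t_k=kT/n$.

By (N1) and (S2), the pair $(\mathcal B_{t_k},\mathcal W_{t_k})$ has the same law as for SLE$_6$. On an enlarged probability space we can therefore find a Brownian half-plane $\mathcal W^k$, decorated by an independent SLE$_6$ $\eta^k$, whose record and unexplored half-plane at time $t_k$ are those of the nest. We mark the objects attached to $(\mathcal W^k,\eta^k)$ with a superscript $k$. Note that $\mathcal W^0=\mathcal W_0$. We use the same pair $(\mathcal W^n,\eta^n)$ for all $n$.

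Each piece $P\in\mathcal P(0,T)$ of the nest has a position in $\mathcal W^k$, given by
$$F^k_P=\begin{cases}f^k_{0,P}&\text{if }P=\mathcal D_u\text{ with }u\le t_k,\\[2pt] f^k_{0,t_k}\circ f_{t_k,P}&\text{otherwise.}\end{cases}$$
The set $F^k_P(\mathbb H)$ does not meet $\eta^k[0,t_k]$. Write $\gamma_k=\eta^k[t_{k-1},t_k]$, and $\gamma_k^*$ for its mirror image.

**Lemma 3.5.** *For $1\le k\le n$, there is a.s. an injective holomorphic map $\Phi_k$ on $\mathbb C\setminus(\gamma_k\cup\gamma_k^*)$ which commutes with conjugation, has a simple pole at infinity, and satisfies*
$$\Phi_k\circ F^k_P=F^{k-1}_P\ \text{ for }P\in\mathcal P(0,T),\qquad \Phi_k(\xi^k(y))=\xi^{k-1}(y)\ \text{ if }\xi^k(y)\notin\gamma_k .$$

*Proof.* Write $s=t_{k-1}$ and $t=t_k$. The two decorated surfaces have the same record at time $s$. On $K^k_s$, let $\Phi_k$ be the homeomorphism $\phi:K^k_s\to K^{k-1}_s$ of (S3).

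By (S4), the rest of $\mathbb H\setminus\gamma_k$ is the disjoint union of the sets $f^k_{0,P}(\mathbb H)$, for $P\in\mathcal P(s,t)$. On each of them set
$$\Phi_k=f^{k-1}_{0,s}\circ f_{s,P}\circ(f^k_{0,P})^{-1}.$$
By (N3), this defines an injective map from $\mathbb H\setminus\gamma_k$ into $\mathbb H$, and $\Phi_k\circ F_P^k=F_P^{k-1}$.

*Continuity.* Let $z\notin\gamma_k$ be a boundary point of $\mathbb H\setminus K^k_s$, and let $z_m\to z$ within this domain. Along a subsequence, the points $w_m=(f^k_{0,s})^{-1}(z_m)$ converge to some $\xi^k_s(y)$ with $f^k_{0,s}(\xi_s^k(y))=z$. This limit is not on $\eta^k_s[0,t-s]$. By (S4), $y$ is then the address of an $s$-contact point $p$ of some $P\in\mathcal P(s,t)$.

By Schwarz reflection, $f^k_{s,P}$ is a local homeomorphism of $\overline{\mathbb H}$ at $p$. Thus $(f^k_{s,P})^{-1}(w_m)\to p$, and (N2) yields
$$\Phi_k(z_m)\longrightarrow f^{k-1}_{0,s}(\xi_s(y)).$$
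If $z\in K^k_s$, this limit equals $\phi(z)$, by (S3). Otherwise $z=\xi^k(y')$ is a real point outside the hull. The relation between $y$ and $y'$ depends only on $Z$, so the limit equals $\xi^{k-1}(y')$.

Hence $\Phi_k$ is continuous on $\overline{\mathbb H}\setminus\gamma_k$, with the stated boundary values.

*Holomorphy.* In $\mathbb H\setminus\gamma_k$, the map $\Phi_k$ is holomorphic away from the boundary $\Sigma$ of $\mathbb H\setminus K_s^k$. It is injective and locally bounded, so $|\Phi_k'|^2$ is locally integrable.

The set $\Sigma$ has zero area and bounds a Hölder domain [28, Theorem 5.2]. By [18, Theorem 1 and Corollary 2], a continuous function that belongs to $W^{1,2}$ off such a set belongs to $W^{1,2}$. We apply this to $\Phi_k$ multiplied by a smooth cutoff function. Weyl's lemma then shows that $\Phi_k$ is holomorphic on $\mathbb H\setminus\gamma_k$.

Finally, extend $\Phi_k$ by reflection. It is injective near infinity and unbounded along $\mathbb R$, so it has a simple pole at infinity. ∎

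### 3.3 Proof of Theorem 3.2

*Step 1: each $\Phi_k$ is close to the identity.* Write $\Phi_k=\alpha_k\widetilde\Phi_k+\beta_k$, with $\alpha_k>0$, $\beta_k\in\mathbb R$ and $\widetilde\Phi_k(z)=z+O(1/z)$. Let $r_k$ be the diameter of $\gamma_k$ and $w_k$ its final point. Lemma 3.3 applies to $\widetilde\Phi_k$.

For $p\in\{0,1\}$, set $\tilde p=(p-\beta_k)/\alpha_k$, and recall that $\xi^k(p)=\xi^{k-1}(p)=p$.

- If $|p-w_k|\ge10r_k$, then $\tilde p=\widetilde\Phi_k(p)$.
- Otherwise $\widetilde\Phi_k(p-20r_k)<\tilde p<\widetilde\Phi_k(p+20r_k)$, since boundary curves are increasing.

In both cases $|\tilde p-p|\le Ce(\gamma_k)$. Consequently, when $e(\gamma_k)$ is smaller than a universal constant,
$$|\alpha_k-1|+|\beta_k|\le Ce(\gamma_k).\tag{3.1}$$

*Step 2: their composition is the identity.* Let $\Omega$ be the complement in $\mathbb C$ of $\eta^n[0,T]$ and of its mirror image. Set $\Psi_k=\Phi_{k+1}\circ\dots\circ\Phi_n$, with $\Psi_n=\mathrm{id}$.

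By backward induction, $\Psi_k$ is well defined and injective on $\Omega$, satisfies $\Psi_k\circ F^n_P=F^k_P$, and its image avoids $\eta^k[0,t_k]$. For real points, this uses that $Z$ determines which points $\xi^k(y)$ lie on $\eta^k[0,t_k]$, by (S4). In particular, $\Psi_0$ does not depend on $n$.

Fix a rational disk $B(z,\rho)\subset\mathbb H$ and an integer $M_0\geq1$. We work on the event that $B(z,\rho)\subset\Omega$ and $\eta^n[0,T]\subset B(0,M_0)$. Constants may now depend on $z$, $\rho$ and $M_0$. Write $\Psi_k(\zeta)=a_k\zeta+b_k+O(1/\zeta)$, and set
$$\Theta_k=|a_k-1|+|b_k|+|\Psi_k(z)-z|+|\Psi_k'(z)-1|,\qquad e_k=e_M(\gamma_k),\qquad M=3M_0+1 .$$

Suppose that $\Theta_k\le1/2$. Since $\Psi_k$ is univalent on $\{|\zeta|>M_0\}$, the values it omits lie in $\overline B(b_k,2a_kM_0)$. Thus $\gamma_k\subset B(0,M)$, so that $e(\gamma_k)=e_k$ and $r_k^2\le Ce_k$. Moreover, by Koebe's quarter theorem, $B(\Psi_k(z),\rho/8)\subset\mathbb H\setminus\gamma_k$.

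If $e_k$ is small enough, Lemma 3.3 gives $|\widetilde\Phi_k-\mathrm{id}|\le Ce_k$ on $B(\Psi_k(z),\rho/16)$. Cauchy's estimate gives the same bound for $|\widetilde\Phi_k'-1|$ at the centre. Together with (3.1), this yields
$$\Theta_{k-1}\le\Theta_k+Ce_k .$$
Since $\Theta_n=0$, we obtain $\Theta_0\le C\sum_ke_k$ whenever this sum is below a fixed constant.

Each $(\mathcal W^k,\eta^k)$ is a half-plane with an independent SLE$_6$, so Lemma 3.4 gives $\mathbb E[\sum_ke_k]\to0$. As $\Theta_0$ does not depend on $n$, it vanishes a.s. Letting $z$, $\rho$ and $M_0$ vary, we get $\Psi_0=\mathrm{id}$. In other words,
$$f_{0,P}=f^n_{0,P}\qquad\text{for every }P\in\mathcal P(0,T).\tag{3.2}$$

*Step 3: the surfaces coincide.* By (3.2) and (N2), the area measures $\mu^n$ of $\mathcal W^n$ and $\mu_0$ of $\mathcal W_0$ agree off $\eta^n[0,T]$. This curve is Lebesgue-null and is part of an SLE$_6$ independent of $\mu^n$, so it is $\mu^n$-null. Thus $\mu^n\le\mu_0$. The two measures have the same law, so they are equal, and $\mathcal W^n=\mathcal W_0$.

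We have found an SLE$_6$ on $\mathcal W_0$, run up to time $T$, with record $\mathcal B_T$, unexplored half-plane $\mathcal W_T$ and inclusions $f_{0,P}$. At a jump time $u$, it is located at the image of the root of $\mathcal D_u$. Jump times are dense, so the curves obtained for different values of $T$ are consistent and define $\eta$. The remaining maps are identified through $f_{s,P}=f_{0,s}^{-1}\circ f_{0,P}$. ∎

## 4 Setup for the peeling explorations

In this section we describe the two models in a common language, and we show that their records converge. The dependence on $\varepsilon$ is often omitted.

### 4.1 The two models

*The Brownian model.* Here $X_0$ is a Brownian half-plane. At step $i$ we remove the hull of radius $\varepsilon$ around the root of $X_{i-1}$. This defines $X_i$ and $G_i,D_i,E_i$, as in (B2). We set $N(t)=\lfloor t\varepsilon^{-3}\rfloor$.

*The discrete model.* Here $X_0$ is the uniform infinite half-plane quadrangulation with simple boundary. We view it as a metric graph, equipped with the degree measure and rooted at the midpoint of a boundary edge. At step $i$ we reveal the face behind the root edge of $X_{i-1}$, and $X_i$ is the infinite component that remains. The boundary interval $[-G_i,D_i]$ is replaced by an arc of length $E_i$. We use the following facts, in lattice units [4, 13, 16].

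- Rooted at an exposed edge, the infinite component is a copy of $X_0$, independent of what has been removed.
- There are at most two bounded components. Given their perimeters, they are independent free Boltzmann quadrangulations with simple boundary. The probability that two of them have perimeters larger than $x$ and $x'$ is $O((xx')^{-3/2})$.
- The variables $G$ and $D$ have the same law, with a tail asymptotic to a multiple of $x^{-3/2}$. Moreover $E\le3$ and $\mathbb E[G]=\mathbb E[D]=\mathbb E[E]/2$.

We multiply distances by $\varepsilon$, and boundary lengths and areas by suitable constants times $\varepsilon^2$ and $\varepsilon^4$. Then $X_0$ converges to the Brownian half-plane [12]. Free Boltzmann quadrangulations whose rescaled perimeter tends to $\ell$ converge to the free Brownian disk of perimeter $\ell$ [13].

These convergences hold for the local Gromov–Hausdorff–Prokhorov–uniform (GHPU) topology. This means that the spaces can be embedded isometrically in a common space, where they converge locally in the Hausdorff sense, the measures converge vaguely, and the curves converge locally uniformly.

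We set $N(t)=\lfloor ct\varepsilon^{-3}\rfloor$, with $c$ chosen so that $N(1)\,\mathbb P(D_1>x)\to\Pi(x)$.

*Common features.* In both models $X_i$ has its own length metric and a boundary curve $\xi_{X_i}$. Its root $x_i=\xi_{X_i}(0)$ lies at signed boundary length $S_i$ from the midpoint of the exposed arc $A_i$. The displacement $S_i$ is a measurable function of the first $i$ removed pieces and of independent randomness. The following properties hold.

**(P1)** The removed pieces are i.i.d. The space $X_i$ has the law of $X_0$, and is independent of the first $i$ pieces and of the extra randomness. This follows by induction from the one-step Markov property and shift invariance.

**(P2)** $X_i$ is a closed subset of $X_{i-1}$ which does not contain $x_{i-1}$. The inclusion is $1$-Lipschitz, and is a chart on $X_i\setminus A_i$. It sends *interior* points, meaning points off the boundary curve, to interior points.

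**(P3)** A boundary point of $X_{i-1}$ with coordinate $y>D_i$ has coordinate $y+E_i/2-D_i-S_i$ in $X_i$. One with coordinate $y<-G_i$ has coordinate $y-E_i/2+G_i-S_i$.

We set
$$\eta^\varepsilon(t)=x_{N(t)},\qquad Z^\varepsilon_t=\sum_{i\le N(t)}\big(E_i/2-G_i,\ E_i/2-D_i\big).$$
Our standing assumption on the rule is the following.

> **Hypothesis (H).** For every $t>0$, $\ \max_{i\le N(t)}|S_1+\dots+S_i|\to0$ in probability as $\varepsilon\to0$.

It holds when the $S_i$ are martingale differences with variance $O(\varepsilon^4)$, since the maximum is then of order at most $\varepsilon^{1/2}$. This covers the midpoint rule and the coin-tossing rule.

### 4.2 Large holes

A *right hole* of step $i$ consists of:

- a compact measured length space $U$, with a closed boundary curve $\xi_U$ of length $\ell$ and root $o=\xi_U(0)$;
- numbers $\rho\ge0$ and $\vartheta\in\mathbb R$;
- a chart from $\{d_U(o,\cdot)>\rho\}$ into $X_{i-1}\setminus(X_i\cup\{x_{i-1}\})$.

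We require that the chart sends interior points to interior points, and sends $\xi_U(y)$ to $\xi_{X_{i-1}}(y+\vartheta)$ for $y\in(0,\ell)$, wherever it is defined. The *defect* of the hole is $\rho+|\vartheta|+|\ell-D_i|$. Left holes are defined symmetrically, with $y\in(-\ell,0)$ and $G_i$ in place of $D_i$.

By (P2), no point $x_m$ belongs to the image of a hole.

**Lemma 4.1.** *One can attach to each step a right hole, as a function of the removed piece and of fresh randomness, so that the following holds for every $x>0$. Conditionally on $D_1>x$, the defect tends to $0$ in probability, and $(D_1,U)$ converges in distribution to $(\ell,\mathcal D)$. Here $\mathbb P(\ell>y)=\Pi(y)/\Pi(x)$ for $y\ge x$, and $\mathcal D$ is a free Brownian disk of perimeter $\ell$. The same holds on the left.*

*Proof.* In the discrete model, take the bounded component with the largest perimeter on the right. Root it at a vertex of the revealed face, and let $\rho=3\varepsilon$. The claim follows from the facts listed in Section 4.1.

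For the Brownian model we use the forest of Section 2.1. Given $D_1=\ell$, the process $Y|_{[0,\ell]}$ is a bridge from $0$ to $\varepsilon$. Fix $v<\ell$. As $\varepsilon\to0$, its law on $[0,v]$ converges in total variation to that of the bridge from $0$ to $0$, by continuity of the transition densities and Scheffé's lemma. The same is then true for some $v=v_\varepsilon$ increasing to $\ell$ slowly enough.

We can thus construct a Brownian disk $U$ of perimeter $\ell$ which, with probability tending to $1$, has the same forest over $[0,v]$ as the half-plane. On this event, let $\rho$ be the maximum of $\varepsilon$ and of the labels of the forest of $U$ over $[v,\ell]$. Otherwise set $\rho=\infty$. By continuity of the labels, $\rho\to0$ in probability.

A point $a\in U$ with $\Lambda_a>\rho$ belongs to the common forest. In either surface, consider a chain started from $a$ whose total $d^\circ$-length is less than $\Lambda_a-\rho$. The labels exceed $\rho$ on all the contour intervals that realise its links. These intervals cannot contain the points $0$ or $v$ of $I$, whose labels are at most $\rho$. They therefore stay in the common forest.

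It follows that the distances from $a$ that are smaller than $\Lambda_a-\rho$ agree in the two surfaces. So the identity of the common forest induces a chart on $\{\Lambda>\rho\}\subset U$, with $\vartheta=0$.

The same argument at level $\varepsilon$ shows that the points of the half-plane lying over $[0,\ell]$ with label larger than $\varepsilon$ form a bounded union of components of $\{\Lambda>\varepsilon\}$. The image of the chart is therefore an open subset of the hull. So we have coupled $U$ with the hull alone, and we may sample the hole from its conditional law given the hull.

Finally, scaling makes the construction measurable in $\ell$. The density of $D_1$ is at most $C\varepsilon^3\ell^{-5/2}$, and we conclude by (2.1) and dominated convergence. ∎

Property (P1) remains true when the holes are added to the removed pieces.

**Proposition 4.2.** *The process $Z^\varepsilon$ converges in distribution, for the Skorokhod topology, to the process $Z$ of (S1). Jointly, the holes attached to its macroscopic jumps converge to the disks $\mathcal D_u$ of (S1), their defects tend to $0$, and $\max_{i\le N(t)}E_i\to0$ for every $t$.*

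*Proof.* The increments of $Z^\varepsilon$ are i.i.d., and are equal to $\varepsilon^2$ times a fixed law. This law is centred, by (2.1) and (B2) in the Brownian model. The variable $\varepsilon^{-2}E_1$ has exponential moments. Moreover,
$$N(1)\,\mathbb P(D_1>x)\to\Pi(x),\qquad N(1)\,\mathbb P(G_1>x)\to\Pi(x),\qquad \mathbb P(G_1\wedge D_1>x)=O(\varepsilon^6).$$
By Lemma 4.1, the steps with $G_i\vee D_i>x$, marked by their side, size and hole, converge to the required marked Poisson process. The stable functional limit theorem gives the joint convergence of $Z^\varepsilon$ to the compensated sum of the jumps. ∎

## 5 The invariance principle

We can now state our main result precisely.

**Theorem 5.1.** *Assume (H). In both models,*
$$(X_0,\eta^\varepsilon,Z^\varepsilon)\xrightarrow[\varepsilon\to0]{(d)}(\mathcal W,\eta,Z),$$
*where the limit is as in Section 2.3. In the Brownian model, $X_0=\mathcal W$ is embedded in $\overline{\mathbb H}$ and the paths converge uniformly on compact sets. In the discrete model, the convergence holds in the local GHPU sense, with $\eta^\varepsilon$ as a second curve.*

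### 5.1 Subsequential limits are Markovian nests

By (P1) and Proposition 4.2, the family made of $Z^\varepsilon$, its macroscopic holes, and the spaces $X_{N(t)}$ for $t\in\mathbb Q_+$ is tight. We use the GHPU topologies for all spaces except $X_0$ in the Brownian model. For that space we use local uniform convergence of $d$ and $\xi$, and vague convergence of $\mu$, on $\overline{\mathbb H}$.

From any sequence $\varepsilon\to0$, extract a subsequence along which this family converges in law. By Skorokhod's representation, we may assume that the convergence is almost sure. We may also assume that the defects, $\max_{i\le N(t)}E_i$, and the maxima in (H) tend to $0$ almost surely.

Denote the limits by $Z$, $(\mathcal D_u)$ and $(\mathcal W_t)_{t\in\mathbb Q_+}$. They satisfy (N1), because independence passes to the limit.

For $P\in\mathcal P(s,t)$, let $P^\varepsilon$ be the space that approximates $P$. Let $f^\varepsilon_{s,P}$ be its map into $X_{N(s)}$, which is an inclusion, preceded by the chart if $P^\varepsilon$ is a hole.

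**Lemma 5.2.** *The maps $f^\varepsilon_{s,P}$ converge, locally uniformly on the interior and $s$-contact points of $P$, to maps $f_{s,P}$ which make the limit a Markovian nest.*

*Proof.* Call a point of $P^\varepsilon$ *regular* if $f^\varepsilon_{s,P}$ is defined there and sends it outside all the arcs $A_i$ with $N(s)<i\le N(t)$. By (P2), $f^\varepsilon_{s,P}$ is a chart on the open set of regular points. Every interior point of its domain is regular.

Consider a closed set of $s$-contact points of $P$, compact if $P$ is a disk. We apply (P3), using the convergence of $Z^\varepsilon$ and the vanishing of the displacements, exposed lengths and defects. For small $\varepsilon$, the boundary points of $P^\varepsilon$ with the same coordinates are regular. Their images are boundary points of $X_{N(s)}$ whose coordinates converge to their addresses.

Let $z$ be an interior or $s$-contact point of $P$, and let $z^\varepsilon\to z$. By the above, there is $r>0$ such that $\overline B(z^\varepsilon,2r)$ consists of regular points for small $\varepsilon$. This ball is compact, so every path of length less than $2r$ started from $f^\varepsilon_{s,P}(z^\varepsilon)$ lifts through the chart. As all our spaces are length spaces,
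$$f^\varepsilon_{s,P}\ \text{ is a measure-preserving isometry from }B(z^\varepsilon,r)\text{ onto }B\big(f^\varepsilon_{s,P}(z^\varepsilon),r\big).\tag{5.1}$$

Suppose first that $P$ has $s$-contact points. The images of these points converge, and together with the interior points they form a connected set. By (5.1) and the Arzelà–Ascoli theorem, the maps $f^\varepsilon_{s,P}$ have subsequential limits on this set. Any such limit $f$ satisfies (5.1), and sends the contact point with address $y$ to $\xi_s(y)$.

The limit $f$ is injective. Indeed, suppose that $f(z)=f(z')$, and let $z'^\varepsilon\to z'$. The image of $z'^\varepsilon$ eventually lies in the ball on the right of (5.1). Since $f^\varepsilon_{s,P}$ is injective, this forces $z'=z$.

Thus $f$ is a chart, and Lemma 2.1 shows that it is holomorphic or antiholomorphic on $\mathbb H$. It maps $\mathbb H$ into $\mathbb H$ and is increasing on a contact arc, so it is holomorphic. It is then determined by its values on that arc. In particular, it does not depend on the subsequence, and we denote it by $f_{s,P}$.

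If $P=\mathcal D_u$ has no $s$-contact point, choose a rational $s'\in(s,u)$ for which it has $s'$-contact points. We then use the identity $f^\varepsilon_{s,P}=f^\varepsilon_{s,s'}\circ f^\varepsilon_{s',P}$, which passes to the limit because $f^\varepsilon_{s,s'}$ is $1$-Lipschitz. This proves (N2) and the composition rule in (N3).

Finally, distinct pieces have disjoint images before the limit. By the argument used for injectivity, (5.1) shows that their images remain disjoint in the limit. ∎

### 5.2 Convergence of the path

*Proof of Theorem 5.1.* By Lemma 5.2 and Theorem 3.2, the limit is the nest of an independent SLE$_6$ $\eta$ on $\mathcal W_0$, with boundary length process $Z$. It remains to prove that $\eta^\varepsilon\to\eta$ locally uniformly, almost surely along our subsequence.

Fix rationals $s<t$, and let $\Gamma=\eta_s[0,t-s]\subset\mathcal W_s$. For each $\varepsilon$, let $x^\varepsilon$ be one of the points $x_m$ with $N(s)\le m<N(t)$, seen in $X_{N(s)}$. It belongs neither to $X_{N(t)}$ nor to the image of a hole.

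By (S4), every point of $\mathcal W_s\setminus\Gamma$ is of the form $f_{s,P}(z)$, where $P\in\mathcal P(s,t)$ and $z$ is an interior or $s$-contact point of $P$. By (5.1), the points $x^\varepsilon$ cannot accumulate there.

They cannot escape to infinity either. The topological boundary of $X_{N(t)}$ in $X_{N(s)}$ consists of irregular points. These have bounded boundary coordinates in $X_{N(t)}$, so they stay within a bounded distance of the root of $X_{N(s)}$. For large $M$, the metric sphere of radius $M$ in $\mathcal W_s$ lies in the unbounded component of $\mathcal W_s\setminus\Gamma$. By (5.1) and compactness, the sphere of radius $M$ in $X_{N(s)}$ is eventually contained in $X_{N(t)}$. A geodesic from a farther point towards the root reaches this sphere before it meets the topological boundary of $X_{N(t)}$. So every farther point also belongs to $X_{N(t)}$.

Hence $(x^\varepsilon)$ is bounded and accumulates only on $\Gamma$. The inclusions $f^\varepsilon_{0,s}$ are $1$-Lipschitz and converge to $f_{0,s}$ on $\mathbb H$, hence locally uniformly on $\overline{\mathbb H}$. Seen in $X_0$, the points $x^\varepsilon$ therefore accumulate only on $f_{0,s}(\Gamma)=\eta[s,t]$.

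Apply this to the intervals of a fine rational subdivision. Since $\eta$ is continuous, we obtain local uniform convergence. The law of the limit does not depend on the subsequence, which completes the proof. ∎

We close with a construction of SLE$_6$ on a fixed sample of the surface, which uses no additional randomness.

**Corollary 5.3.** *Consider the midpoint rule in the Brownian model. There is a deterministic sequence $\varepsilon_j\to0$ such that, almost surely, the measures $\frac1m\sum_{j\le m}\delta_{\eta^{\varepsilon_j}}$ converge weakly to the conditional law of $\eta$ given $\mathcal W$.*

*Proof.* Let $(F_p)$ be a countable convergence-determining family of bounded continuous functions on the Skorokhod space. Set $V^\varepsilon_p=F_p(\eta^\varepsilon)-\mathbb E[F_p(\eta)\mid\mathcal W]$.

These variables are bounded functions of $\mathcal W$. By Theorem 5.1 and the density of continuous functions of $\mathcal W$, they tend to $0$ weakly in $L^2$. We can thus choose $\varepsilon_m$ inductively so that $|\mathbb E[V_p^{\varepsilon_j}V_p^{\varepsilon_m}]|\le2^{-m}$ for all $j,p<m$.

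The averages $\frac1m\sum_{j\le m}V_p^{\varepsilon_j}$ then have second moment $O(1/m)$. They tend to $0$ a.s. along the squares, and along all integers by boundedness. ∎

## Notation index

- $d,\mu,\xi$: metric, area measure and boundary curve (Section 2.1)
- $G,D,E$: lengths removed on the left, removed on the right, and exposed (Section 2.1)
- $Z,\mathcal D_u,\mathcal B_t,\mathcal W_t$: length process, disks, record and unexplored half-plane (Section 2.3)
- $\mathcal P(s,t),f_{s,P}$: pieces and their inclusions into $\mathcal W_s$ (Section 2.3)
- $X_i,x_i,A_i,S_i$: unexplored space, root, exposed arc and displacement after step $i$ (Section 4.1)
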